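\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand\Zb{\mathbb{Z}}
\newcommand\Rb{\mathbb{R}}
\newcommand\Cb{\mathbb{C}}
\newcommand\Db{\mathbb{D}}
\newcommand\Eb{\mathbb{E}}
\newcommand\Hc{\mathcal{H}}
\newcommand\Gc{\mathcal{G}}
\newcommand\Rc{\mathcal{R}}
\newcommand\Cc{\mathcal{C}}
\newcommand\Wc{\mathcal{W}}
\newcommand\re{\mathrm{Re}\,}
\newcommand\Fh{{}_2F_1}

\begin{document}
\title{Painlev\'e VI and conformal covariance\\ in an off-critical scaling limit of the planar Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Ising model on a square lattice of mesh $\delta$ in a simply connected domain, with inverse temperature exceeding the critical value by $r\delta/4$ times the density of the Poincar\'e metric. For every $r>0$, all spin correlations are shown to have conformally covariant scaling limits. They are given by Fredholm determinants attached to the Dirac operator of mass $r$ on the hyperbolic disk. The two-point function is a Painlev\'e~VI tau function, and the magnetization is a ratio of Barnes functions, as predicted by Doyon and Fonseca. We also find that mass and distance can be exchanged: for integer $r$, the two-point function at hyperbolic distance $d$ equals, up to an explicit factor, the diagonal correlation $\langle\sigma_{0,0}\sigma_{r,r}\rangle$ of the homogeneous model at $\sinh^22\beta=e^{d}$.
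\end{abstract}

\tableofcontents

\section{Introduction}
Painlev\'e equations entered statistical mechanics with the work of Wu, McCoy, Tracy and Barouch \cite{wmtb}. When the temperature of the square lattice Ising model approaches the critical one at the same rate as the mesh tends to zero, the spin-spin correlation converges to a function built from a Painlev\'e~III transcendent. Sato, Miwa and Jimbo \cite{smj} traced this fact to monodromy preserving deformations of the Dirac equation in the plane.

The continuum half of this story has a hyperbolic version. Palmer, Beatty and Tracy \cite{pbt} attached a tau function to the Dirac operator with branch points on the Poincar\'e disk, and related it to Painlev\'e~VI. Lisovyy \cite{lisovyy} obtained a Fredholm determinant for this function, and later identified it with the hypergeometric kernel determinant \cite{dyson}. Doyon and Fonseca \cite{df} studied the Ising field theory on the same space. Using Ward identities and operator product expansions, they predicted that its two-point function is governed by Painlev\'e~VI, and gave a formula for the magnetization (see also \cite{doyon}). The lattice half has been missing: to our knowledge, none of these functions has been obtained as a scaling limit of a statistical model. Regular hyperbolic tilings are of no use here, since they cannot be refined.

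In two dimensions a conformal factor of the metric can be absorbed into the mass of a fermion. One may therefore keep the lattice flat and let the temperature vary. In a half-plane this leads to couplings which deviate from the critical value like the inverse distance to the boundary. Such a model was introduced by Hilhorst and van Leeuwen \cite{hvl}, who found continuously varying surface exponents. Its conformal covariance has been argued on physical grounds, see the review \cite{ipt}. Convergence of spin correlations in planar domains is known at criticality \cite{chi} and for constant mass \cite{park,cim}. The magnetization of general layered models was written in terms of Hankel determinants in \cite{chm}. Correlations with a variable mass, smooth up to the boundary, were constructed directly in the continuum in \cite{pvw}, and dimers with variable mass were treated in \cite{bmr}.

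Let us define the model. The domain $\Omega$ is either bounded and simply connected, or a half-plane. We write $\rho(z)|dz|$ for its Poincar\'e metric of curvature $-1$, and $d(\cdot,\cdot)$ for the corresponding distance. Let $E_\delta$ be the set of edges of $\delta\Zb^2$ lying at distance at least $4\delta$ from $\Cb\backslash\Omega$. In the half-plane we keep only the edges in $|z|\leq R_\delta$, where $R_\delta\to\infty$ arbitrarily; this includes the infinite-volume limit. Spins $\pm1$ live on the faces of the plane graph $E_\delta$, and the outer face carries $+1$. A configuration has weight $\exp\sum_e\beta_e\sigma_{e^+}\sigma_{e^-}$, where $e^\pm$ are the faces adjacent to $e$ and
\begin{equation}\label{couplings}
\beta_e=\beta_c+\frac{r}{4}\,\delta\rho(e),\qquad \beta_c=\frac12\ln(1+\sqrt2).
\end{equation}
Here $\rho(e)$ is the value at the midpoint of $e$. By $\sigma_a$ we mean the spin of any lattice square whose centre tends to $a$ as $\delta\to0$. The Barnes function is denoted by $G$.

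\begin{thm}\label{main}
Let $r>0$.

\textup{(i)} For any distinct points $a_1,\ldots,a_n\in\Omega$,
\begin{equation}\label{limit}
\lim_{\delta\to0}\delta^{-n/8}\,\Eb\left[\sigma_{a_1}\cdots\sigma_{a_n}\right]=A_r^{\,n}\,\tau(a_1,\ldots,a_n)\prod_{j=1}^n\rho(a_j)^{1/8},\qquad
A_r^2=2^{3/8}\,\frac{G(r+\frac12)G(r+\frac32)}{G(r+1)^2}.
\end{equation}
The function $\tau$ is given by the Fredholm determinant \textup{(\ref{taudef})}. It is invariant under conformal maps of $(\Omega,a_1,\ldots,a_n)$, and equals $1$ for $n=1$.

\textup{(ii)} For $n=2$, put $t=e^{-2d(a_1,a_2)}$. Then $\tau=\det(1+LL^T)$, where for $j,k\geq0$
\begin{equation}\label{cauchy}
L_{jk}=\frac{\sqrt{u_jv_k}\;t^{(r+1+j+k)/2}}{r+1+j+k},\quad
u_j=\frac{\Gamma(j+\frac12)\Gamma(j+r+\frac12)}{\pi\,j!\,\Gamma(j+r+1)},\quad
v_k=\frac{\Gamma(k+\frac32)\Gamma(k+r+\frac32)}{\pi\,k!\,\Gamma(k+r+1)}.
\end{equation}
The function $\zeta=t(t-1)\frac{d}{dt}\ln\tau$ satisfies the $\sigma$-form of Painlev\'e~VI
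\begin{equation}\label{pvi}
\bigl(t(t-1)\zeta''\bigr)^2+4\zeta'\bigl(t\zeta'-\zeta\bigr)\bigl((t-1)\zeta'-\zeta-\tfrac14\bigr)=r^2\bigl((t-1)\zeta'-\zeta\bigr)^2 .
\end{equation}

\textup{(iii)} Let $\Cc_N(t)=\langle\sigma_{0,0}\sigma_{N,N}\rangle$ be the diagonal correlation of the homogeneous model on $\Zb^2$ at $\sinh^42\beta=1/t$. The sequence $\Cc_N(t)$, $N\geq1$, has a unique interpolation $\Cc_r(t)$ which is bounded and holomorphic in $\re r>0$, and for $n=2$
\begin{equation}\label{duality}
\tau=(1-t)^{-1/4}\,\Cc_r(t).
\end{equation}
The behaviour of $\tau$ at long and short distances is
\begin{align}
\label{long}\tau&=1+\frac{\Gamma(r+\frac12)\Gamma(r+\frac32)}{2\pi\,\Gamma(r+2)^2}\,t^{r+1}+O(t^{r+2}),&&t\to0,\\
\label{short}\tau&\simeq\Cc_r(1)\,(1-t)^{-1/4},\qquad \Cc_r(1)=\frac{G(\frac12)G(\frac32)G(r+1)^2}{G(r+\frac12)G(r+\frac32)},&&t\to1.
\end{align}
\end{thm}

Some comments may be useful. Since $\rho^{1/8}$ transforms with weight $1/8$, the limits (\ref{limit}) obey the same covariance rule as the critical correlations. The critical point is thus the end $r=0$ of a half-line of conformally covariant scaling limits. By (\ref{long}), these have different decay exponents. At $r=0$ our expressions reduce to the one- and two-point functions of \cite{chi}, while $A_r^2\simeq2^{3/8}r^{1/4}$ as $r\to\infty$, in agreement with the Onsager--Yang formula.

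In the normalization $\langle\sigma\sigma\rangle\simeq d^{-1/4}$, the theorem gives $\langle\sigma\rangle^2=2^{1/4}/\Cc_r(1)$. This is the infinite product predicted in \cite[Eq.~(1.14)]{df}. The Painlev\'e equation of \cite{df} is written in the variable $\tanh^2(d/2)$. In our variable $t$ one finds exactly the equation obtained by Jimbo and Miwa \cite{jm} for $\Cc_N(t)$, with the lattice distance $N$ replaced by the mass $r$. We have not seen the identity (\ref{duality}) in the literature.

Two difficulties have to be overcome. The mass blows up along a boundary of arbitrary regularity, and at each spin the continuum Dirac operator has a family of extensions, from which the lattice must select one. Both are handled by soft arguments. The Kac--Ward matrix is a contraction in the ordered phase, as observed by Lis \cite{lis14}. This bounds the lattice Green operators uniformly, in the norm of the hyperbolic plane. Their weak limits are identified by antisymmetry alone. The correlations are then written as determinants for which weak convergence is enough, in the spirit of the localization used in \cite{pbt,lisovyy}.

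The paper is arranged as follows. Section~2 introduces the lattice and continuum Dirac operators and proves convergence of their Green operators. Section~3 treats the ratios $\Eb[\sigma_{a_1}\cdots\sigma_{a_n}]/\prod_j\Eb[\sigma_{a_j}]$. The two-point function is computed in Section~4, and the magnetization in Section~5. An interior estimate for lattice solutions is proved in the Appendix.

\section{Dirac operators with one branch point}
\subsection{Preliminaries}
Fix a conformal map $\varphi$ of $\Omega$ onto the unit disk $\Db$ and put $h=1-|\varphi|^2$, so that $|\varphi'|=h\rho/2$. By the Koebe theorem, $\frac12\leq\rho(z)\,\mathrm{dist}(z,\partial\Omega)\leq2$. Hence the edges of $E_\delta$ have hyperbolic length at most $\frac12$. Both $\rho$ and $h$ change by bounded factors over bounded hyperbolic distances, and so
\begin{equation}\label{small}
\mathrm{diam}\,\varphi(e)\leq C\delta\rho(e)h(e),\qquad\quad \max_{e\in E_\delta}\mathrm{diam}\,\varphi(e)\to0\quad\text{as }\delta\to0 .
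\end{equation}
For the second statement, note that $\delta\rho\to0$ on the compact set $\{h\geq\epsilon\}$, while $\delta\rho h\leq\epsilon$ on the remaining edges.

Join the points $\varphi(a_j)$ to the unit circle by disjoint smooth simple arcs. Choose real functions in $C^\infty(\overline\Db)$ with disjoint supports, the $j$th one being equal to $1$ near the $j$th closed arc. If $\Omega$ is a half-plane, the supports should avoid $\varphi(\infty)$. Pulling back by $\varphi$, we obtain branch cuts $\ell_j$ and cutoff functions $\chi_j$ on $\Omega$.

On the lattice we perturb $\ell_j$ by an amount tending to zero with $\delta$, so that it starts in the square of $\sigma_{a_j}$, avoids the vertices, and crosses edges transversally. Put $\varepsilon_j(e)=-1$ if it crosses $e$ an odd number of times, and $\varepsilon_j(e)=1$ otherwise. For $I\subset\{1,\ldots,n\}$ let $\varepsilon_I=\prod_{j\in I}\varepsilon_j$. Since $\Omega$ is simply connected, every cut ends in the outer face.

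\subsection{Kac--Ward operator}
The oriented edge from $z$ to $z+i^k\delta$ is denoted by $(z,k)$, $k\in\Zb_4$. Functions of oriented edges are thus $\Cb^4$-valued functions on $\delta\Zb^2$. Define
\[
(U\psi)(z,k)=\psi(z+i^k\delta,k),\qquad (J\psi)(z,k)=\psi(z+i^k\delta,k+2),\qquad(\Rc\psi)(z,k)=i^{-k}\,\overline{\psi(z,k)} .
\]
Let $x_c=\sqrt2-1$, and let $B$ be the hermitian $4\times4$ matrix with $B_{kk}=x_c$, $B_{k,k\pm1}=x_ce^{\pm i\pi/4}$, $B_{k,k+2}=0$. It is circulant, and diagonalizing it we find
\begin{equation}\label{B}
B=P-x_c^2(1-P),
\end{equation}
where $P$ is the orthogonal projection on the span of $f_+=\frac12(1)_{k}$ and $f_-=\frac12(i^{-k})_k$.

Let $\Hc^\delta$ be the space of functions supported on the oriented edges of $E_\delta$, with $\|\psi\|^2=\delta^2\sum_e\rho(e)|\psi(e)|^2$. Adjoints in this space are denoted by $\dag$. We set
\begin{equation}\label{Ddelta}
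D^\delta_I=\frac{2}{\delta\rho}\left(W-\varepsilon_I\,UB\right),\qquad W(e)=e^{r\delta\rho(e)/2},
\end{equation}
where the product $UB$ is compressed to $\Hc^\delta$. We write $D^\delta$ for $I=\emptyset$ and $D_j^\delta$ for $I=\{j\}$.

\begin{prop}\label{kw}
The operator $D_I^\delta$ has an inverse $\Gc_I^\delta$ with $\|\Gc_I^\delta\|\leq1/r$. Moreover,
\begin{gather}
\label{kwf}\Eb\Bigl[\,\prod_{j\in I}\sigma_{a_j}\Bigr]^2=\frac{\det D_I^\delta}{\det D^\delta},\\
\label{latsym}(\Gc_I^\delta)^\dag=(\varepsilon_IJ)\,\Gc_I^\delta\,(\varepsilon_IJ),\qquad \Rc\Gc_I^\delta=\Gc_I^\delta\Rc .
\end{gather}
\end{prop}
$\blacksquare$ By (\ref{B}), $\varepsilon_IUB$ is a contraction in $\ell^2$. Hence
\[
\re\langle\psi,D_I^\delta\psi\rangle\geq2\delta\sum_e(W(e)-1)|\psi(e)|^2\geq r\|\psi\|^2,
\]
which gives the first claim.

Domain walls of spin configurations are exactly the even subgraphs of $E_\delta$. An edge has weight $e^{-2\beta_e}=x_c/W(e)$, and $\prod_{j\in I}\sigma_{a_j}$ is the product of $\varepsilon_I$ over the domain walls. The Kac--Ward formula (see \cite{lis16}) holds for arbitrary real weights $x_e$. It says that the square of the generating function of even subgraphs is $\det(1-\Lambda)$, where $\Lambda_{ee'}=x_e\exp\frac i2\angle(e,e')$ if $e'$ continues $e$ without backtracking, and $\Lambda_{ee'}=0$ otherwise. For $x_e=\varepsilon_I(e)x_c/W(e)$ we have $\Lambda=W^{-1}\varepsilon_IUB$. This proves (\ref{kwf}).

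The symmetries are standard, cf.~\cite{cck}. Let $\Sigma$ be the map $k\mapsto k+2$, so that $JU=\Sigma$. The involution $\varepsilon_IJ$ commutes with $W$ and $\rho$, and $\varepsilon_IJ(W-\varepsilon_IUB)=\varepsilon_IJW-\Sigma B$ is hermitian in $\ell^2$. This gives the first relation in (\ref{latsym}). The second holds because $\Rc$ commutes with $U$ and $B$. $\square$

\subsection{Green operators on the hyperbolic disk}
Let $\gamma_1,\gamma_2,\gamma_3$ be the Pauli matrices. On $\Hc=L^2(\Omega,\rho\,d^2z;\Cb^2)$ consider
\begin{equation}\label{D}
D=r-\frac1\rho\begin{pmatrix}0&2\partial_z\\2\partial_{\bar z}&0\end{pmatrix}=r-\rho^{-1}(\gamma_1\partial_x+\gamma_2\partial_y),\qquad \Rc(\psi_1,\psi_2)=(\bar\psi_2,\bar\psi_1).
\end{equation}
The substitution $\psi\mapsto\mathrm{diag}(\varphi'^{\,1/2},\bar\varphi'^{\,1/2})\,\psi\circ\varphi$ is unitary, and intertwines $D$, $\gamma_3$ and $\Rc$ on $\Db$ with the same operators on $\Omega$. Thus $D$ is the Dirac operator of mass $r$ on the hyperbolic plane.

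We write $D_j\psi=f$ if $\psi$ and $f$, continued across $\ell_j$ with a change of sign, satisfy $D\psi=f$ in the sense of distributions away from $a_j$. No condition at $a_j$ is imposed other than $\psi\in\Hc$.

\begin{prop}\label{unique}
In $\Hc$ one has $\ker D=0$ and $\dim\ker D_j\leq1$. There is at most one bounded operator $\Gc_j$ such that
\begin{equation}\label{char}
D_j\Gc_j=1,\qquad \gamma_3\Gc_j\ \text{is self-adjoint},\qquad \Rc\Gc_j=\Gc_j\Rc .
\end{equation}
\end{prop}
$\blacksquare$ We may take $\Omega=\Db$, $a_j=0$ and $z=se^{i\vartheta}$. A solution splits into partial waves $(f(s)e^{il\vartheta},g(s)e^{i(l+1)\vartheta})$, with $l\in\Zb$ for $D$ and $l\in\Zb+\frac12$ for $D_j$. These satisfy
\[
f'-\frac ls f=r\rho g,\qquad g'+\frac{l+1}sg=r\rho f .
\]
The function $I(s)=s\,\re f\bar g$ has derivative $rs\rho(|f|^2+|g|^2)$. Since $\int|I|\rho\,ds<\infty$ and $\int^1\rho\,ds=\infty$, we have $I(1)=0$. Therefore $I(0)<0$ for every nonzero solution in $\Hc$.

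The exponents at $s=0$ are $l$ and $-l-1$. For $l\neq-\frac12$ only the larger one is square integrable, and it gives $I(0)=0$. For $l=-\frac12$ we have $(f,g)\simeq s^{-1/2}(c_1,c_2)$ and $I(0)=\re c_1\bar c_2$. A two-dimensional kernel would contain a nonzero solution with $c_1=0$, which is impossible.

Let $Z$ be the difference of two operators satisfying (\ref{char}). Then $Z\gamma_3$ is self-adjoint with range in $\ker D_j$, so it is a real multiple of the projection on $\ker D_j$. This projection commutes with $\Rc$. On the other hand, $\Rc$ anticommutes with $\gamma_3$, hence with $Z\gamma_3$. It follows that $Z=0$. $\square$

\subsection{Convergence of the Green operators}
We embed $\Hc^\delta$ isometrically into $L^2(\Omega,\rho\,d^2z;\Cb^4)$. To this end, the value $\psi(z,k)$ is spread over the square of side $\delta$ centred at $z$, and multiplied by $(\rho(e)/\rho)^{1/2}$, where $e=(z,k)$. Lattice operators are extended by zero. The space $\Hc$ is identified with the range of $P$ by $\psi\mapsto\psi_1f_++\psi_2f_-$.

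Under this identification $\Sigma$ becomes $\gamma_3$, and the two definitions of $\Rc$ agree. If $\partial_k=i^k\partial_z+i^{-k}\partial_{\bar z}$ is the derivative in the direction $i^k$, then
\begin{equation}\label{PdP}
2P\,\mathrm{diag}(\partial_k)\,P=\gamma_1\partial_x+\gamma_2\partial_y .
\end{equation}

\begin{prop}\label{weak}
As $\delta\to0$, the operators $\Gc^\delta$ and $\Gc^\delta_j$ converge weakly to operators $\Gc$ and $\Gc_j$ on $\Hc$, extended by zero. Here $\Gc$ is the unique right inverse of $D$, and $\Gc_j$ is the unique solution of \textup{(\ref{char})}.
\end{prop}
$\blacksquare$ By Proposition~\ref{kw}, weak limit points exist, and it suffices to identify them. Let $\psi$ be a weak limit of $\Gc^\delta f$. For a test function $g\in C_0^\infty(\Omega;\Cb^4)$, Taylor expansion gives, uniformly on its support,
\[
(D^\delta)^\dag g=\frac2{\delta\rho}(1-B)g+rg+\frac2\rho B\,\mathrm{diag}(\partial_k)g+o(1).
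\]
Pair this with $\Gc^\delta f$. Multiplying by $\delta$ we get $(1-B)\psi=0$, that is, $\psi=P\psi$. Taking $g=Pg$ and using (\ref{PdP}), we get $D\psi=Pf$.

Near any point other than $a_j$, the operator $D_j^\delta$ is conjugate to $D^\delta$ by the function equal to $\pm1$ on the two sides of the cut. The same argument then shows that a weak limit of $\Gc_j^\delta f$ solves $D_j\psi=Pf$.

The operators $\varepsilon_IJ$ are self-adjoint and converge strongly to $\Sigma$. Thus (\ref{latsym}) passes to the limit. In particular, a limit point vanishes on the range of $1-P$. It remains to apply Proposition~\ref{unique}. $\square$\vspace{0.2cm}

\noindent\textbf{Remark}. The operator $D_j\gamma_3$ is the Dirac hamiltonian of \cite{lisovyy} with flux $\nu=-\frac12$, no uniform field, and $\mu=r$. The two resolvents computed there have one regular spinor component, and are exchanged by $\Rc$. The Ising model selects neither of them: by Proposition~\ref{unique}, $\Gc_j$ corresponds to their arithmetic mean.

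\section{Tau function}
\subsection{General setting}
Put $X_j=[D,\chi_j]$ and $X_j^\delta=[D^\delta,\chi_j]$, where on the lattice $\chi_j$ is evaluated at the origin of an edge. Define an $n\times n$ matrix of operators on $\Hc$ by
\begin{equation}\label{M}
M_{ii}=0,\qquad M_{ij}=(\Gc_i-\Gc)\,X_i\,\Gc\,X_j\quad(i\neq j),
\end{equation}
and define $M^\delta$ in the same way on the lattice. Let
\[
\tau^\delta(a_1,\ldots,a_n)=\frac{\Eb[\sigma_{a_1}\cdots\sigma_{a_n}]}{\Eb[\sigma_{a_1}]\cdots\Eb[\sigma_{a_n}]} .
\]
By the Griffiths inequalities, $\tau^\delta\geq1$.

\begin{prop}\label{latdet}
For small $\delta$ one has $(\tau^\delta)^2=\det(1+M^\delta)$.
\end{prop}
$\blacksquare$ We drop the index $\delta$. Let $V_j=D_j-D$. By (\ref{small}), for small $\delta$ we have
\[
D_{\{1,\ldots,n\}}=D+\sum_jV_j,\qquad V_j=\chi_jV_j\chi_j,\qquad \chi_iD\chi_j=0\quad(i\neq j).
\]
The determinant of $1+\Gc\sum_jV_j$ equals that of the block matrix $(\delta_{ij}+V_i\Gc)$. Divide its $i$th row on the left by $1+V_i\Gc$. Then (\ref{kwf}) gives
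\[
\tau^2=\det\bigl(\delta_{ij}+(1-\delta_{ij})T_i\Gc\bigr),\qquad T_i=(1+V_i\Gc)^{-1}V_i .
\]
We have $T_i=V_i-V_i\Gc_iV_i$ and $\Gc T_i\Gc=\Gc-\Gc_i$. Consequently $T_i=\chi_iD(\Gc-\Gc_i)D\chi_i$. Moving the block diagonal factor $\chi_iD$ from the left to the right, we replace $T_i\Gc$ by $(\Gc-\Gc_i)D\chi_i\Gc\chi_jD$. Finally, for $i\neq j$,
\[
D\chi_i\Gc\chi_jD=D\chi_i\Gc(D\chi_j-X_j)=-(\chi_iD+X_i)\Gc X_j=-X_i\Gc X_j .\qquad\square
\]

\subsection{Passage to the limit}
Let $F_j\subset\Omega$ be the preimages of disjoint closed neighbourhoods of the supports of $\chi_j\circ\varphi^{-1}$ in $\overline\Db$. In the half-plane we take them bounded. Tile $\Omega$ by Whitney squares $Q$, whose sides are comparable to $\eta\,\mathrm{dist}(Q,\partial\Omega)$ for a small fixed $\eta$. Let $Q^*$ be the concentric square four times larger, and $\Wc_j$ the family of squares meeting $F_j$. For small $\eta$, if $Q\in\Wc_i$ and $j\neq i$, then $Q^*$ meets no square of $\Wc_j$.

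On the lattice, $1_Q$ is the indicator of the edges with origin in $Q$. The following estimate is proved in the Appendix.

\begin{lem}\label{local}
Let $Q\in\bigcup_j\Wc_j$. Consider the map $\psi\mapsto1_Q\psi$ on the space of $\psi\in\Hc^\delta$ such that $D^\delta\psi=0$ on $Q^*$. Its singular values satisfy $s_k\leq C/k$, with $C$ independent of $Q$ and of small $\delta$. For fixed $Q$, if $\psi_\delta$ is a bounded sequence of such solutions with $\delta\to0$, then $1_Q\psi_\delta$ is precompact. The same holds for $(D^\delta)^\dag$.
\end{lem}

\begin{prop}\label{hs}
For $i\neq j$, the operators $X_i^\delta\Gc^\delta X_j^\delta$ converge in the Hilbert--Schmidt norm $\|\cdot\|_2$ to $\hat X_i\Gc\hat X_j$, where $\hat X_j=-2\rho^{-1}\mathrm{diag}(\partial_k\chi_j)B$.
\end{prop}
$\blacksquare$ Let $h_Q$ be the value of $h$ at the centre of $Q$, and $w_j=\sum_{Q\in\Wc_j}h_Q1_Q$. The hyperbolic areas of the squares are bounded below, so that
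\begin{equation}\label{area}
\sum_Qh_Q^2\leq C\int_\Omega h^2\rho^2\,d^2z=4\pi C .
\end{equation}
The operator $X_j^\delta$ is $UB$ multiplied by $-2\bigl(\chi_j(z+i^k\delta)-\chi_j(z)\bigr)/\delta\rho(e)$. By (\ref{small}), this factor is $O(h(e))$ and vanishes unless both ends of $e$ lie in $F_j$. Hence $X_j^\delta w_j^{-1}$ and $w_j^{-1}X_j^\delta$ are uniformly bounded. Together with their adjoints, they converge strongly to $\hat X_jw_j^{-1}$ and $w_j^{-1}\hat X_j$. It is therefore enough to show that $w_i\Gc^\delta w_j\to w_i\Gc w_j$ in $\|\cdot\|_2$.

For $Q\in\Wc_i$, the range of $\Gc^\delta w_j$ consists of solutions on $Q^*$. Lemma~\ref{local} then gives $\|1_Q\Gc^\delta w_j\|_2\leq C$. Similarly, $\|w_i\Gc^\delta1_{Q'}\|_2\leq C$ for $Q'\in\Wc_j$. In view of (\ref{area}), we may discard all but finitely many squares with a uniformly small error. We are left with a single block $Z_\delta=1_Q\Gc^\delta1_{Q'}$.

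This block converges weakly to $Z=1_Q\Gc1_{Q'}$. By the lemma, its Schatten $3/2$-norm is bounded, and so $Z$ is compact. By the precompactness statement, $Z_\delta^\dag\to Z^\dag$ strongly. Thus $f_\delta\to f$ weakly implies $Z_\delta f_\delta\to Zf$ weakly, and then strongly by precompactness again. It follows that $\|Z_\delta-Z\|\to0$. Interpolation with the $3/2$-norm gives $\|Z_\delta-Z\|_2\to0$. $\square$\vspace{0.2cm}

Recall that the regularized determinant $\det_2(1+M)$, equal to $\det(1+M)e^{-\mathrm{Tr}\,M}$ for trace class $M$, is uniformly continuous on bounded sets of Hilbert--Schmidt operators \cite{simon}.

\begin{thm}\label{ratio}
As $\delta\to0$, the ratio $\tau^\delta$ converges to
\begin{equation}\label{taudef}
\tau(a_1,\ldots,a_n)=\bigl[{\det}_2(1+M)\bigr]^{1/2}.
\end{equation}
This quantity does not depend on the cuts and cutoffs, and is conformally invariant.
\end{thm}
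$\blacksquare$ Since $\mathrm{Tr}\,M^\delta=0$, we may replace $\det$ by $\det_2$ in Proposition~\ref{latdet}. Write $M^\delta=Y^\delta Z^\delta$, where $Y^\delta=\mathrm{diag}(\Gc_i^\delta-\Gc^\delta)$. Then $Y^\delta$ is bounded and converges weakly, while $Z^\delta$ converges in $\|\cdot\|_2$. Up to a uniformly small error, $Z^\delta$ can be replaced by a fixed operator of finite rank. The determinant then involves only finitely many matrix elements of $Y^\delta$, and so it converges. In the limit, each $\hat X_j$ stands cyclically between two projections $P$. Since $P\hat X_jP=X_j$ by (\ref{PdP}), we obtain (\ref{taudef}).

All ingredients of $M$ are transported by $\varphi$, so that the determinants for $\Omega$ and $\Db$ coincide. For $\Db$, the determinant is the limit of a lattice quantity in which no choices were made. $\square$

\section{Two-point tau function}
\subsection{Dirac equation on the Poincar\'e strip}
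By conformal invariance we may work on the strip $|y|<\pi/2$, where $\varphi(z)=\tanh(z/2)$ and $\rho=1/\cos y$. Take $a_1=0$, $a_2=d$, $\ell_1=(-\infty,0]$ and $\ell_2=[d,\infty)$. Let $\chi_1=\chi_1(x)$ decrease from $1$ to $0$ inside $(0,d/4)$, and let $\chi_2(x)=\chi_1(d-x)$.

A constant unitary change of the spinor basis brings $D$ to the real form
\[
D=\cos y\;\gamma_1(H-\partial_x),\qquad H=\begin{pmatrix}0&r\rho+\partial_y\\r\rho-\partial_y&0\end{pmatrix},\qquad X_j=-\cos y\;\chi_j'\,\gamma_1 .
\]
In this basis, (\ref{char}) says that $\Gc_j$ is real and $\gamma_2\Gc_j$ is self-adjoint. The reflections
\[
(\Pi_x\psi)(x,y)=\gamma_3\psi(d-x,y),\qquad(\Pi_y\psi)(x,y)=\gamma_1\psi(x,-y)
\]
are real, commute with $D$, and anticommute with $\gamma_2$. By uniqueness, both commute with $\Gc$, the operator $\Pi_y$ commutes with $\Gc_1$, and $\Gc_2=\Pi_x\Gc_1\Pi_x$. The words even and odd will refer to $\Pi_y$.

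Put $\Delta=r+\frac12$ and $\xi=\frac12(1-\sin y)$. The equation $HF=sF$ has the solution
\[
F(y,s)=\begin{pmatrix}F_1\\F_2\end{pmatrix}=\frac{2^{\Delta-1}}{\sqrt\pi\,\Gamma(\Delta)}\left(\frac{\xi}{1-\xi}\right)^{r/2}
\begin{pmatrix}\frac s\Delta\sqrt{\xi(1-\xi)}\;\Fh(1+s,1-s;\Delta+1;\xi)\\[2pt]\Fh(s,-s;\Delta;\xi)\end{pmatrix},
\]
which is $O(\cos^ry)$ as $y\to\pi/2$. Note that $F(y,-s)=-\gamma_3F(y,s)$. Let $p(s)$ and $q(s)$ be the values of $F_1+F_2$ and $F_1-F_2$ at $y=0$. A contiguous relation reduces $p(s)$ to $\Fh(s,1-s;\Delta;\frac12)$, which is evaluated by Bailey's formula. We get
\begin{equation}\label{pq}
p(s)=-q(-s)=\frac1{\Gamma\bigl(\frac{\Delta+s}2\bigr)\Gamma\bigl(\frac{\Delta+1-s}2\bigr)},\qquad
\frac{q(s)}{p(s)}=-\frac{g(-s)}{g(s)},\qquad g(s)=\frac{\Gamma\bigl(\frac{\Delta+1+s}2\bigr)}{\Gamma\bigl(\frac{\Delta+s}2\bigr)} .
\end{equation}
In $\re s\geq0$ the function $g$ has no zeros or poles, and $g(s)^2=s/2+O(1)$.

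Set $\omega_n=\Delta+n$ for $n\geq0$. The solution $F(\cdot,s)$ is even at the zeros $s=\omega_{2j},\,-\omega_{2k+1}$ of $q$, and odd at the opposite points. By Euler's transformation, $F_2(y,\omega_n)$ is $\xi^{r/2}(1-\xi)^{(r+1)/2}$ times a polynomial of degree $n$ in $\xi$. Also, $F_1(y,\omega_n)=\pm F_2(-y,\omega_n)$. It follows that the eigenfunctions $F(\cdot,\pm\omega_n)$ form an orthogonal basis of $L^2(dy;\Cb^2)$. Denote their norms by $\nu_n$, and put
\[
e_n^\pm(x,y)=\nu_n^{-1}e^{\pm\omega_nx}F(y,\pm\omega_n).
\]
These functions solve $De_n^\pm=0$, and $\Pi_xe_n^-=-e^{-\omega_nd}e_n^+$.

Integration by parts gives two identities. First, if $q(\lambda)=0$, then
\begin{equation}\label{green}
2\int_0^{\pi/2}F(y,\lambda)\cdot F(y,s)\,dy=\frac{p(\lambda)q(s)}{s-\lambda},\qquad\text{hence}\qquad\|F(\cdot,\lambda)\|^2=p(\lambda)q'(\lambda).
\end{equation}
Second, for $s\in i\Rb$,
\begin{equation}\label{energy}
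r\int_0^{\pi/2}\left|\frac{F(y,s)}{p(s)}\right|^2\rho\,dy=-\frac12\re\frac{q(s)}{p(s)}=\frac{\re g(s)^2}{2|g(s)|^2}=O\left(\frac1{1+|s|}\right).
\end{equation}

If $\psi,f\in\Hc$ and $D\psi=f$ for $x$ in some interval, the equation may be projected on each $F(\cdot,\pm\omega_n)$. Indeed, cutoffs near $y=\pm\pi/2$ with derivative $O(\rho)$ produce vanishing errors, because $\int|F|^2\rho\,dy<\infty$. The coefficient $c_\lambda(x)$ of the normalized mode with eigenvalue $\lambda$ is then square integrable, and $(\lambda-\partial_x)c_\lambda$ is the corresponding coefficient of $\rho\gamma_1f$.

\subsection{Form factors}
Let $\psi_n=(\Gc_1-\Gc)X_1e_n^+$. This function belongs to $\Hc$ and solves $D\psi_n=0$ for $x>0$. Hence
\[
\psi_n=\sum_mS_{mn}\,e_m^-\qquad(x>0).
\]
The numbers $S_{mn}$ are the two-particle form factors of the spin. In \cite{df} such form factors were obtained from formal symmetry arguments. We compute them by the Wiener--Hopf method.

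\begin{prop}\label{ff}
The matrix $S$ is real and antisymmetric, and $S_{mn}=0$ if $m+n$ is even. For suitable signs $\epsilon_n=\pm1$,
\[
S_{2k+1,2j}=\epsilon_{2k+1}\epsilon_{2j}\,\frac{\sqrt{u_jv_k}}{r+1+j+k}.
\]
\end{prop}
$\blacksquare$ The functions $e_n^+$ and $e_m^-$ have parities $(-1)^n$ and $(-1)^{m+1}$, which gives the selection rule. Using $\gamma_1\gamma_2=i\gamma_3$ and $\int\chi_1'dx=-1$, we find $\langle X_1e_m^+,\gamma_2\psi_n\rangle=-iS_{mn}$. This matrix is hermitian, because $\gamma_2(\Gc_1-\Gc)$ is self-adjoint. As $S$ is real, it is antisymmetric.

Since $\chi_1e_n^+\in\Hc$, we have $\Gc X_1e_n^+=\chi_1e_n^+$. Therefore $e_n^++\psi_n=(1-\chi_1)e_n^++\Gc_1X_1e_n^+$ is annihilated by $D_1$. We now construct this solution explicitly. For a bounded function $b(s)=O(|s|^{-1/2})$, put
\[
\Psi_b(x,y)=\int_{i\Rb}b(s)\,\frac{F(y,s)}{p(s)}\,e^{sx}\,\frac{ds}{2\pi i},\qquad y>0 .
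\]
By (\ref{energy}) and the Plancherel theorem, this is a solution of finite norm in the upper half of the strip. At $y=0$ the sum and the difference of its components are tempered distributions in $x$, namely the transforms of $b(s)$ and of $-b(s)g(-s)/g(s)$.

The even extension of a solution to $y<0$ jumps across the real axis by a multiple of the difference of its components. The odd extension jumps by a multiple of their sum, and multiplication by $\mathrm{sgn}\,y$ exchanges the two extensions. Thus the even extension is annihilated by $D_1$ if the difference vanishes for $x>0$ and the sum vanishes for $x<0$. For the odd extension the two conditions are interchanged. Recall that the transform of a polynomially bounded function holomorphic in $\re s\leq0$ (in $\re s\geq0$) vanishes for $x>0$ (for $x<0$).

First take $b(s)=1/g(-s)$. Then the odd extension of $\Psi_b$ is a nonzero element of $\ker D_1$. By Proposition~\ref{unique}, \emph{$\ker D_1$ contains no nonzero even function}.

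Next let $n=2j$, $\lambda=\omega_n$ and $b(s)=g(s)/(s-\lambda)$. Consider
\[
\Psi=e_n^++\frac{p(\lambda)}{\nu_ng(\lambda)}\,\Psi_b .
\]
The difference of its components vanishes for $x>0$, because $q(\lambda)=0$ and $g(-s)/(s-\lambda)$ is holomorphic in $\re s\leq0$. The sum vanishes for $x<0$, because the contribution of the pole $s=\lambda$ cancels that of $e_n^+$. So the even extension of $\Psi$ is annihilated by $D_1$. It differs from $e_n^++\psi_n$ by an even element of $\ker D_1$, and hence coincides with it.

Let $m=2k+1$. Projecting $\psi_n$ on $F(\cdot,-\omega_m)$ by means of (\ref{green}), we obtain for $x>0$
\[
S_{mn}e^{-\omega_mx}=-\frac{p(\omega_n)p(-\omega_m)}{\nu_n\nu_m\,g(\omega_n)}\int_{i\Rb}\frac{g(-s)\,e^{sx}}{(s-\omega_n)(s+\omega_m)}\,\frac{ds}{2\pi i}.
\]
The only pole on the left is $s=-\omega_m$, so that
\[
S_{mn}=\frac{p(\omega_n)}{\nu_n\,g(\omega_n)}\cdot\frac{p(-\omega_m)g(\omega_m)}{\nu_m}\cdot\frac1{\omega_m+\omega_n}.
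\]
By (\ref{pq}) and (\ref{green}), the squares of the first two factors are
\[
\frac1{g'(-\omega_{2j})\,g(\omega_{2j})}=2u_j,\qquad -g(\omega_{2k+1})\mathop{\mathrm{res}}_{s=-\omega_{2k+1}}g(s)=2v_k .
\]
Finally, $\omega_m+\omega_n=2(r+1+j+k)$. $\square$

\subsection{Fredholm determinant representation}
For $f\in\Hc$, let $f_n(x)$ be its coefficient along $\nu_n^{-1}F(\cdot,\omega_n)$. Solving the equations for $c_\lambda(x)$, we find that to the left of the support of $\chi_2'$
\[
\Gc X_2f=\sum_n\phi_n(f)\,e_n^+,\qquad\phi_n(f)=-\int\chi_2'(x)\,e^{-\omega_nx}f_n(x)\,dx .
\]
Thus $M_{12}=\sum_n\psi_n\otimes\phi_n$, where $\|\psi_n\|\leq Ce^{\omega_nd/4}$ and $\|\phi_n\|\leq Ce^{-3\omega_nd/4}$. Also $M_{21}=\Pi_xM_{12}\Pi_x$. Consequently
\[
\tau^2=\det(1-M_{12}M_{21})=\det\bigl(1-(M_{12}\Pi_x)^2\bigr).
\]
The operator $M_{12}\Pi_x$ is a product of two Hilbert--Schmidt operators. The first has columns $e^{-\omega_nd/2}\psi_n$, and the second has rows $e^{\omega_md/2}\phi_m\Pi_x$. Since $\phi_m(\Pi_x\psi_n)=e^{-\omega_md}S_{mn}$, their product in the opposite order is the matrix $\bigl(e^{-(\omega_m+\omega_n)d/2}S_{mn}\bigr)$.

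Order the indices so that the even ones come first. By Proposition~\ref{ff}, this matrix is conjugate to $\left(\begin{smallmatrix}0&-L\\L^T&0\end{smallmatrix}\right)$, with $L$ given by (\ref{cauchy}). We conclude that
\begin{equation}\label{LL}
\tau=\det(1+LL^T).
\end{equation}
The term $L_{00}^2$ in the expansion of this determinant gives (\ref{long}).

\subsection{Relation to Painlev\'e VI}
We use the following result on the hypergeometric kernel. It is due to Borodin and Deift \cite{bd} in the range of parameters relevant to representation theory. The general case is derived in \cite[Section~5]{dyson}. Let $\re c>0$, $c\neq a+b$, and
\begin{align*}
\mathsf A(x)&=x^{\frac c2}(1-x)^{-\frac{a+b}2}\,\Fh\bigl(a,b;c;\tfrac x{x-1}\bigr),\\
\mathsf B(x)&=x^{1+\frac c2}(1-x)^{-1-\frac{a+b}2}\,\Fh\bigl(a+1,b+1;c+2;\tfrac x{x-1}\bigr).
\end{align*}
Let $K$ be the operator on $L^2(0,t)$ whose kernel is any constant multiple of $\bigl(\mathsf A(x)\mathsf B(y)-\mathsf B(x)\mathsf A(y)\bigr)/(y-x)$. Put $\alpha=(c-a-b)/2$. Then $\zeta=t(t-1)\frac d{dt}\ln\det(1-K)$ satisfies
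\begin{equation}\label{bd}
\bigl(t(1-t)\zeta''\bigr)^2+4(\zeta'-\alpha^2)(t\zeta'-\zeta)^2-4\zeta'(t\zeta'-\zeta)(\zeta'-c\alpha-ab)=c^2\zeta'^2 .
\end{equation}
For $(a,b,c)=(\frac12,-\frac12,r)$ this equation is (\ref{pvi}).

Integrating monomials over $(0,t)$, we may rewrite (\ref{LL}) as $\tau=\det(1+\mathsf K)$, where $\mathsf K$ acts on $L^2(0,t)$ with the kernel
\[
\mathsf K(x,y)=\sum_{j,k\geq0}\frac{u_jv_k}{r+1+j+k}\,x^{j+r/2}y^{k+r/2}.
\]
We claim that, for the above values of $a,b,c$,
\begin{equation}\label{kernel}
(x-y)\mathsf K(x,y)=\frac{u_0v_0}{r+1}\sqrt{\frac{1-x}{1-y}}\;\bigl(\mathsf B(x)\mathsf A(y)-\mathsf A(x)\mathsf B(y)\bigr).
\end{equation}
Indeed, Pfaff's transformation gives
\begin{align*}
\mathsf A(x)&=x^{r/2}(1-x)^{\mp1/2}\,\Fh(\mp\tfrac12,r\mp\tfrac12;r;x),\\
\mathsf B(x)&=x^{1+r/2}(1-x)^{\mp1/2}\,\Fh(1\mp\tfrac12,r+1\mp\tfrac12;r+2;x).
\end{align*}
Use the upper signs for $x$ and the lower ones for $y$. The coefficient of $x^{j+r/2}y^{k+r/2}$ on either side of (\ref{kernel}) is then found to be
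\[
u_jv_k\,\frac{jk+\frac r2(j+k)+\frac14(j-k)}{(j-\frac12)(j+r-\frac12)(k+\frac12)(k+r+\frac12)},
\]
understood by continuity when $r=\frac12$ and $j=0$. The square root in (\ref{kernel}) does not affect the determinant. Hence (\ref{bd}) applies, and part (ii) of Theorem~\ref{main} is proved.

\subsection{Relation to the diagonal correlations}
Let $\kappa=\sqrt t$. We recall three facts about the homogeneous model in the ordered phase.
\begin{itemize}
\item $\Cc_N(t)$ is the $N\times N$ Toeplitz determinant with symbol $\bigl((1-\kappa/w)/(1-\kappa w)\bigr)^{1/2}$, $|w|=1$. At $t=1$ it is given by Wu's formula, which is the expression for $\Cc_r(1)$ in (\ref{short}) with $r=N$ \cite{mw}.
\item The logarithmic derivative $t(t-1)\frac d{dt}\ln\bigl[(1-t)^{-1/4}\Cc_N(t)\bigr]$ satisfies (\ref{pvi}) with $r=N$ \cite{jm,fw}.
\item Let $b(w)=\bigl((1-\kappa w)(1-\kappa/w)\bigr)^{1/2}$, and let $H_N(b)=(b_{N+1+i+j})_{i,j\geq0}$ be the Hankel matrix of its Fourier coefficients. The Geronimo--Case--Borodin--Okounkov identity \cite{bo} gives $\Cc_N(t)=(1-t)^{1/4}\det\bigl(1-H_N(b)H_N(1/b)\bigr)$ for all $N\geq0$, with $\Cc_0=1$.
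\end{itemize}
Put $\varpi(\xi)=\sqrt{(\kappa/\xi-1)(1-\kappa\xi)}$. Shrinking the contour onto $[0,\kappa]$ we get, for $m\geq1$,
\[
b_m=-\frac1\pi\int_0^\kappa\xi^{m-1}\varpi(\xi)\,d\xi,\qquad(1/b)_m=\frac1\pi\int_0^\kappa\frac{\xi^{m-1}}{\varpi(\xi)}\,d\xi .
\]
Expansion of the determinant now gives the known form factor series (cf.~\cite{lm}). Namely, $\Cc_N(t)$ is the value at $r=N$ of
\begin{equation}\label{series}
\Cc_r(t)=(1-t)^{1/4}\sum_{n\geq0}\frac1{(n!\,\pi^n)^2}\int_{(0,\kappa)^{2n}}\left[\det\frac1{1-\xi_i\eta_j}\right]^2\prod_{i=1}^n(\xi_i\eta_i)^r\,\frac{\varpi(\xi_i)}{\varpi(\eta_i)}\,d\xi_i\,d\eta_i .
\end{equation}
All terms are positive for real $r$. Hence $\Cc_r(t)$ is holomorphic in $\re r>0$, and $|\Cc_r(t)|\leq\Cc_0(t)=1$. A bounded holomorphic function in this half-plane which vanishes at the positive integers is zero, since these points violate the Blaschke condition. So (\ref{series}) is the unique bounded interpolation.

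Let us prove (\ref{duality}) for a positive integer $r=N$. Both sides are analytic in $|t|<1$. The term $n=1$ of (\ref{series}) is, to leading order, a product of two beta integrals, and shows that $(1-t)^{-1/4}\Cc_N(t)$ has the expansion (\ref{long}). The two logarithmic derivatives are therefore power series solutions of (\ref{pvi}) with the same leading term $c_0t^{N+1}\neq0$. Suppose that their difference starts with $c_1t^m$, where $m>N+1$ and $c_1\neq0$. Subtracting the two equations, we find at order $t^{N+m-1}$
\[
2c_0c_1N(N+1)\,m\,(m-1-N)=0,
\]
a contradiction. Thus (\ref{duality}) holds for integer $r$.

For complex $r$ with $\re r>0$, Stirling's formula gives $|L_{jk}|^2\leq C(k+1)^{1/2}t^{j+k}$, with $C$ independent of $r$. For fixed $t$, the determinant (\ref{LL}) is therefore holomorphic in $\re r>0$ and bounded by $\exp\sum|L_{jk}|^2$. The same uniqueness principle extends (\ref{duality}) to all $r$.

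Finally, let $t\to1$. The functions $r\mapsto\Cc_r(t)$ are bounded by $1$, and converge at the positive integers to Wu's values. The Barnes quotient in (\ref{short}) is holomorphic in $\re r\geq0$ and is $O(|r|^{-1/4})$ at infinity. By Montel's theorem and uniqueness, it is the limit of $\Cc_r(t)$ for all $r>0$. This proves part (iii).

\section{Magnetization}
It remains to find the asymptotics of $\Eb[\sigma_a]$. We deduce it from (\ref{short}) and from the fact that the model is critical at short distances. For the homogeneous model the latter means that
\begin{equation}\label{tracy}
\lim_{x\to0}\;\limsup_{N\to\infty}\;\frac{\Cc_N(1-x/N)}{\Cc_N(1)}=1 .
\end{equation}
This follows from \cite{wmtb} and Tracy's solution of the constant problem \cite{tracy}. It is also contained in the uniform asymptotics of \cite{cik}, taken with $\alpha=0$, $\beta=-\frac12$.

Fix $a\in\Omega$ and a small $\epsilon>0$. Consider the square of $\sigma_a$ and its two translates by $\pm\lfloor\epsilon/\delta\rfloor\delta(1+i)$. Any two of these three squares, say $b$ and $c$, are $N$ diagonal steps apart, with $N\delta\to\epsilon$ or $2\epsilon$. In this section, $\simeq$ means that the ratio tends to $1$ when first $\delta\to0$ and then $\epsilon\to0$.

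\begin{prop}\label{uv}
One has $\Eb[\sigma_b\sigma_c]\simeq\Cc_N(1)$.
\end{prop}
$\blacksquare$ All couplings are at least $\beta_c$, and the boundary condition is $+$. The Griffiths inequalities therefore give $\Eb[\sigma_b\sigma_c]\geq\Cc_N(1)$.

For the upper bound, fix a closed box $\mathsf Q\subset\Omega$ centred at $a$, and put $\beta'=\beta_c+\frac r4\delta\max_{\mathsf Q}\rho$. By the same inequalities, $\Eb[\sigma_b\sigma_c]\leq\langle\sigma_b\sigma_c\rangle^+_{\mathsf Q,\beta'}$, the correlation of the homogeneous model in $\mathsf Q$ with $+$ boundary conditions.

Consider the random-cluster representation \cite{grimmett} of the homogeneous model at $\beta'$ in the whole plane. Let $\mathcal A$ be the event that an open circuit in $\mathsf Q$ surrounds the disk $|z-a|\leq2\epsilon$. Given the outermost such circuit, the law inside it is the wired one. The points $b$ and $c$ are then connected with probability at least $\langle\sigma_b\sigma_c\rangle^+_{\mathsf Q,\beta'}$. Hence
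\[
\mathbb P(\mathcal A)\,\Eb[\sigma_b\sigma_c]\leq\Cc_N(t'),\qquad t'=\sinh^{-4}2\beta'=1-O(\delta).
\]
At $\beta_c$, each dyadic annulus contains an open circuit with probability bounded below, whatever the boundary conditions \cite{dhn}. By monotonicity in $\beta$, we get $\mathbb P(\mathcal A)\simeq1$. Since $N(1-t')=O(\epsilon)$, the claim follows from (\ref{tracy}). $\square$\vspace{0.2cm}

Wu's formula gives $\Cc_N(1)\simeq G(\frac12)G(\frac32)N^{-1/4}$. On the other hand, $1-e^{-2d(b,c)}\simeq2\sqrt2\,N\delta\rho(a)$. Combining Proposition~\ref{uv}, Theorem~\ref{ratio} and (\ref{short}), we obtain
\[
\Eb[\sigma_b]\,\Eb[\sigma_c]=\frac{\Eb[\sigma_b\sigma_c]}{\tau^\delta(b,c)}\simeq\frac{G(\frac12)G(\frac32)}{\Cc_r(1)}\,\bigl(2\sqrt2\,\delta\rho(a)\bigr)^{1/4}=A_r^2\,\bigl(\delta\rho(a)\bigr)^{1/4}.
\]
This holds for each of the three pairs. Multiply the two relations involving $a$ and divide by the third one. The result is $\Eb[\sigma_a]^2\simeq A_r^2(\delta\rho(a))^{1/4}$, and neither side depends on $\epsilon$. Thus $\delta^{-1/8}\Eb[\sigma_a]\to A_r\rho(a)^{1/8}$. Together with Theorem~\ref{ratio}, this gives (\ref{limit}) and completes the proof of Theorem~\ref{main}.

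\section{Concluding remarks}
The exact form of (\ref{couplings}) is not important. The proof only requires that $4(\beta_e-\beta_c)/\delta\rho(e)$ stay between two positive constants and tend to $r$ uniformly on compact subsets of $\Omega$.

Two further predictions of \cite{df} are not proved here. One concerns the correlations of disorder operators. The other is that the theory with $+$ boundary conditions continues to $-\frac12<r<0$. The formulas of Theorem~\ref{main} make sense in this range, and $A_r$ vanishes at $r=-\frac12$. The bound of Proposition~\ref{kw}, however, would have to be replaced by a sharp lattice Hardy inequality.

Our derivation of (\ref{duality}) passes through the differential equation. It would be interesting to see the exchange of mass and distance directly on the lattice.

\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}
\addcontentsline{toc}{section}{Appendix}
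\section*{Appendix}
Here we prove Lemma~\ref{local}. On the full lattice, $1-UB$ has the symbol $1-U(p)B$, where $U(p)=\mathrm{diag}(e^{ip_1},e^{ip_2},e^{-ip_1},e^{-ip_2})$. We first check that
\begin{equation}\label{symbol}
\bigl\|(1-U(p)B)^{-1}\bigr\|\leq C/|p|,\qquad p\in[-\pi,\pi]^2\backslash\{0\}.
\end{equation}
Suppose that $U(p)Bf=f$ with $f\neq0$. Then $f=Pf$ by (\ref{B}), so that $U(p)f=f$. A nonzero vector $c_1f_++c_2f_-$ has at most one vanishing component, and therefore $p=0$.

Near $p=0$, write the symbol in blocks with respect to $P$ and $1-P$. The first diagonal block is $-\frac i2(\gamma_1p_1+\gamma_2p_2)+O(|p|^2)$, by (\ref{PdP}). The second is $1+x_c^2+O(|p|)$, and the off-diagonal blocks are $O(|p|)$. Taking the Schur complement, we obtain (\ref{symbol}).

Let $N\delta$ be the side of $Q$. If $N\leq100$, the map $\psi\mapsto1_Q\psi$ has bounded rank and norm at most $1$, and there is nothing to prove. Otherwise all lattice edges near $Q^*$ belong to $E_\delta$. On $Q^*$ we have $W-1=O(1/N)$, and $\rho$ is constant up to a bounded factor, so that we may use $\ell^2$ norms.

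Let $Q'\subset Q''$ be two consecutive squares among $Q$, its concentric double, and $Q^*$. Take a cutoff $\theta$, equal to $1$ on $Q'$ and supported well inside $Q''$, with increments $O(1/N)$ along edges. For a solution $\psi$ we have
\[
(1-UB)\,\theta\psi=-\theta(W-1)\psi-[U,\theta]B\psi .
\]
By (\ref{symbol}) and the Plancherel theorem, the lattice gradient satisfies
\begin{equation}\label{h1}
\|\nabla(\theta\psi)\|_{\ell^2}\leq CN^{-1}\|\psi\|_{\ell^2(Q'')} .
\end{equation}
Divide $Q'$ into $m^2$ equal squares. By the discrete Poincar\'e inequality, $\psi$ differs on $Q'$ from its averages over these squares by at most $Cm^{-1}\|\psi\|_{\ell^2(Q'')}$. The restriction of solutions from $Q''$ to $Q'$ thus has singular values $O(k^{-1/2})$. Composing the two restrictions gives $s_k\leq C/k$.

For fixed $Q$, the estimate (\ref{h1}) bounds the $L^2$ modulus of continuity of the embedded functions. Precompactness follows from the Kolmogorov--Riesz theorem. The operator $(D^\delta)^\dag=\frac2{\delta\rho}(W-BU^*)$ has the adjoint symbol and is treated in the same way. $\square$

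\begin{thebibliography}{99}
\small
\bibitem{bmr} N. Berestycki, S. Mason, L. Rey, \textit{Massive holomorphicity of near-critical dimers and sine-Gordon model}, arXiv:2603.06498.
\bibitem{bd} A. Borodin, P. Deift, \textit{Fredholm determinants, Jimbo--Miwa--Ueno $\tau$-functions, and representation theory}, Comm. Pure Appl. Math. \textbf{55} (2002), 1160--1230.
\bibitem{bo} A. Borodin, A. Okounkov, \textit{A Fredholm determinant formula for Toeplitz determinants}, Integral Equations Operator Theory \textbf{37} (2000), 386--396.
\bibitem{cck} D. Chelkak, D. Cimasoni, A. Kassel, \textit{Revisiting the combinatorics of the 2D Ising model}, Ann. Inst. H. Poincar\'e D \textbf{4} (2017), 309--385.
\bibitem{chi} D. Chelkak, C. Hongler, K. Izyurov, \textit{Conformal invariance of spin correlations in the planar Ising model}, Ann. of Math. \textbf{181} (2015), 1087--1138.
\bibitem{chm} D. Chelkak, C. Hongler, R. Mahfouf, \textit{Magnetization in the zig-zag layered Ising model and orthogonal polynomials}, arXiv:1904.09168.
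\bibitem{cim} D. Chelkak, K. Izyurov, R. Mahfouf, \textit{Universality of spin correlations in the Ising model on isoradial graphs}, arXiv:2104.12858.
\bibitem{cik} T. Claeys, A. Its, I. Krasovsky, \textit{Emergence of a singularity for Toeplitz determinants and Painlev\'e V}, Duke Math. J. \textbf{160} (2011), 207--262.
\bibitem{doyon} B. Doyon, \textit{Two-point correlation functions of scaling fields in the Dirac theory on the Poincar\'e disk}, Nucl. Phys. B \textbf{675} (2003), 607--630.
\bibitem{df} B. Doyon, P. Fonseca, \textit{Ising field theory on a pseudosphere}, J. Stat. Mech. (2004), P07002; hep-th/0404136.
\bibitem{dhn} H. Duminil-Copin, C. Hongler, P. Nolin, \textit{Connection probabilities and RSW-type bounds for the two-dimensional FK Ising model}, Comm. Pure Appl. Math. \textbf{64} (2011), 1165--1198.
\bibitem{fw} P. J. Forrester, N. S. Witte, \textit{Application of the $\tau$-function theory of Painlev\'e equations to random matrices: PVI, the JUE, CyUE, cJUE and scaled limits}, Nagoya Math. J. \textbf{174} (2004), 29--114.
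\bibitem{grimmett} G. Grimmett, \textit{The random-cluster model}, Springer, 2006.
\bibitem{hvl} H. J. Hilhorst, J. M. J. van Leeuwen, \textit{Nonuniversal and anomalous surface critical behavior in an inhomogeneous semi-infinite Ising model}, Phys. Rev. Lett. \textbf{47} (1981), 1188--1190.
\bibitem{ipt} F. Igl\'oi, I. Peschel, L. Turban, \textit{Inhomogeneous systems with unusual critical behaviour}, Adv. Phys. \textbf{42} (1993), 683--740.
\bibitem{jm} M. Jimbo, T. Miwa, \textit{Studies on holonomic quantum fields XVII}, Proc. Japan Acad. A \textbf{56} (1980), 405--410; erratum \textbf{57} (1981), 347.
\bibitem{lis14} M. Lis, \textit{Phase transition free regions in the Ising model via the Kac--Ward operator}, Comm. Math. Phys. \textbf{331} (2014), 1071--1086.
\bibitem{lis16} M. Lis, \textit{A short proof of the Kac--Ward formula}, Ann. Inst. H. Poincar\'e D \textbf{3} (2016), 45--53.
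\bibitem{lisovyy} O. Lisovyy, \textit{On Painlev\'e VI transcendents related to the Dirac operator on the hyperbolic disk}, J. Math. Phys. \textbf{49} (2008), 093507; arXiv:0710.5744.
\bibitem{dyson} O. Lisovyy, \textit{Dyson's constant for the hypergeometric kernel}, in: New trends in quantum integrable systems, World Scientific, 2011, 243--267; arXiv:0910.1914.
\bibitem{lm} I. Lyberg, B. M. McCoy, \textit{Form factor expansion of the row and diagonal correlation functions of the two-dimensional Ising model}, J. Phys. A \textbf{40} (2007), 3329--3346.
\bibitem{mw} B. M. McCoy, T. T. Wu, \textit{The two-dimensional Ising model}, Harvard University Press, 1973.
\bibitem{pbt} J. Palmer, M. Beatty, C. A. Tracy, \textit{Tau functions for the Dirac operator on the Poincar\'e disk}, Comm. Math. Phys. \textbf{165} (1994), 97--173.
\bibitem{park} S. C. Park, \textit{Massive scaling limit of the Ising model: subcritical analysis and isomonodromy}, arXiv:1811.06636.
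\bibitem{pvw} S. C. Park, T. Virtanen, C. Webb, \textit{Near-critical Ising, sine-Gordon at the free fermion point, and bosonization}, arXiv:2512.11304.
\bibitem{smj} M. Sato, T. Miwa, M. Jimbo, \textit{Holonomic quantum fields III, IV}, Publ. RIMS \textbf{15} (1979), 577--629, 871--972.
\bibitem{simon} B. Simon, \textit{Trace ideals and their applications}, 2nd ed., AMS, 2005.
\bibitem{tracy} C. A. Tracy, \textit{Asymptotics of a $\tau$-function arising in the two-dimensional Ising model}, Comm. Math. Phys. \textbf{142} (1991), 297--311.
\bibitem{wmtb} T. T. Wu, B. M. McCoy, C. A. Tracy, E. Barouch, \textit{Spin-spin correlation functions for the two-dimensional Ising model: exact theory in the scaling region}, Phys. Rev. B \textbf{13} (1976), 316--374.
\end{thebibliography}
\end{document}
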